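\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\title{Laws in symmetric groups and in random towers of graphs.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20E26, 20B30; Secondary 20E05, 20E08, 60B15, 68R15}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\E}{{\mathbf{E}}}
\renewcommand{\P}{{\mathbf{P}}}
\newcommand{\F}{{\mathcal{F}}}
\newcommand{\Sym}{{\operatorname{Sym}}}

\begin{document}

\begin{abstract}
A {\it law} of a group is a non-trivial word that evaluates to the identity under every substitution. For the symmetric group $\Sym(n)$ the known lower bounds on the length of a law are linear in $n$. We improve them by a power.

\medskip
\noindent{\bf Theorem A.} Every element of length $\ell\ge 2$ in a free group lies outside some subgroup of index $O(\ell^{4/5}\log \ell)$. Hence every law of $\Sym(n)$ has length $\Omega\big((n/\log n)^{5/4}\big)$.

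\medskip
For words without high powers the index can be lowered to $\ell^{1/2+o(1)}$. The proofs rest on edges that a path crosses exactly once, the device by which Glasner resolves dependence in random towers of graphs. With the same device we prove a conjecture of Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag: with high probability a word of length $\ell$ has an embedded lift after $O(\log\ell)$ random $2$-lifts. As a result, random Cayley graphs of iterated wreath products have girth exponential in the number of levels.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{From residual finiteness to laws.}
Let $w\neq 1$ be an element of a finitely generated free group. Some subgroup of finite index misses $w$, and we write $D(w)$ for the least such index. Equivalently, $D(w)$ is the least $n$ for which $w$ is not a law of $\Sym(n)$. The growth of this {\it divisibility function} in terms of the length $\ell$ of $w$ is a basic problem in quantitative residual finiteness \cite{BM,KT}.

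The classical proof of residual finiteness draws $w$ as a path and completes the path to a Schreier graph. It gives $D(w)\le \ell+1$. Buskin \cite{Bus} improved this to $D(w)\le \ell/2+2$, so that a law of $\Sym(n)$ has length at least $2n-O(1)$. In the other direction, Kozma and Thom \cite{KT} constructed laws of length $\exp(O(\log^4 n\log\log n))$. To the best of our knowledge Buskin's bound has not been improved, and it has remained open whether $\Sym(n)$ has laws of length $O(n)$.

\subsection{A superlinear bound.}
Our main result shows that it does not.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every reduced word $w$ of length $\ell\ge2$, in any number of letters, satisfies
$$D(w)\le C\,\ell^{4/5}\log\ell .$$
Consequently every law of $\Sym(n)$ has length $\Omega\big((n/\log n)^{5/4}\big)$.
\end{theorem}

\subsection{Words without high powers.}
When $w$ has no long periodic stretches our construction can be iterated, and the exponent improves.

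\begin{theorem}\label{thm:powerfree}
Fix an integer $E\ge2$. If a reduced word $w$ of length $\ell\ge2$ has no non-empty subword of the form $v^E$, then
$$D(w)\le \sqrt{\ell}\,\exp\big(C_E\sqrt{\log\ell}\,\big),$$
where $C_E$ depends only on $E$. So a law of $\Sym(n)$ with no $E$-th powers has length at least $n^{2-o(1)}$.
\end{theorem}

\subsection{Random towers.}
Let $H<\Sym(d)$ be transitive, with $d\ge2$. Let $W_n(H)$ be its $n$-fold iterated wreath product and $W(H)$ the inverse limit, acting on the $d$-ary rooted tree. Substitute independent Haar-random elements of $W(H)$ for the letters, and let $X_n$ be the resulting Schreier graph on the $n^{th}$ level. For $d=2$ this is a tower of iterated random $2$-lifts.

Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag \cite{GHSSV} showed that the girth of a random Cayley graph of $G=W_n(\Z/p\Z)$ lies between a constant times $\log\log|G|$ and a power of $\log|G|$. They expected the upper bound to be nearer the truth. In this connection they made a conjecture, phrased in terms of a toy model for genetics: for $d=2$, with probability at least $1/2$, a reduced word of length $\ell$ has a lift to level $O(\log \ell)$ whose edges are all different. Their argument needs a number of levels linear in $\ell$. We prove the conjecture.

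\begin{theorem}\label{thm:tower}
With the above notation:
\begin{enumerate}
\item The path traced in $X_n$ by a reduced word of length $\ell\ge1$, starting at a uniformly random vertex, repeats a vertex with probability at most $320\,\ell^6(2/3)^n$.
\item Fix $k$. With probability tending to $1$ as $n\to\infty$, $k$ independent uniform elements of $W_n(H)$ satisfy no non-trivial relation of length at most $2^{n/15}$.
\end{enumerate}
\end{theorem}

Since $\log|W_n(H)|$ has order $d^n$, the girth is at least a positive power of $\log|G|$.

\subsection{Private edges.}
Call an edge of a path {\it private} if the path crosses it exactly once. Glasner \cite{Gla} makes dependent words independent by passing to a cover in which each of them has a private edge that the others avoid. The random label on such an edge randomizes the whole word. His cover is found by a limiting argument, with no bound on its size. Here we ask how cheaply private edges can be obtained.

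They play two roles. First, a subword with a private edge is unlikely to close up, and this in turn produces private edges in longer subwords. Induction on scales then gives Theorem \ref{thm:tower}, as well as a return estimate for uniform permutations. Second, the return estimate lets us send many subwords of $w$ through one small random graph, where they share edges heavily, and bring each of them out along edges of its own. This is our main technical Theorem \ref{thm:technical}. It is a quantitative relative of the combinatorial form of Glasner's theorem. Splicing the loose ends together gives a small graph in which $w$ does not close up.

Several tools are borrowed. Folded graphs are due to Stallings \cite{Sta}, and exposing random permutations one edge at a time goes back to Broder and Shamir \cite{BS}. Looking for a private edge inside a shortest repetition appears in \cite{GHSSV}. Aperiodic subwords were used as markers by Robson \cite{Rob1} in his work on separating words by automata.

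\subsection{Arrangement of the paper.}
Each statement is referred to by the number of the subsection containing it. Section \ref{sec:notation} fixes notation. Section \ref{sec:applications} states the main technical theorem and derives Theorems \ref{thm:main} and \ref{thm:powerfree} from it. The technical theorem is proved in Section \ref{sec:proof}, and Theorem \ref{thm:tower} in Section \ref{sec:tower}. Section \ref{sec:compare} compares our bounds with those known for automata.

\section{Background and notation}\label{sec:notation}
\subsection{Folded graphs.}
For a word $u=u_1\cdots u_m$ put $u[i,j]=u_{i+1}\cdots u_j$. We picture $u$ as a path whose vertices $0,\ldots,m$ are called {\it positions}.

The directed edges of our graphs are labeled by letters and their inverses, and opposite edges carry inverse labels. When we count crossings, an edge is identified with its opposite. A {\it leaf} is a vertex of degree one. A graph is {\it folded} if the edges leaving any one vertex have distinct labels.

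In a finite folded graph each letter defines a partial injection of the vertex set, which extends to a permutation. Therefore, {\it if $w$ can be read from one vertex to a different vertex in a folded graph with $n$ vertices, then $D(w)\le n$.}

\subsection{Periods and tags.}
A word $u$ has {\it period} $\pi\ge1$ if $u_i=u_{i+\pi}$ whenever both letters are defined. We will use the theorem of Fine and Wilf \cite{FW} in the following form: two bi-infinite sequences with periods $\pi,\pi'$ that agree at $\pi+\pi'$ consecutive places are equal.

\begin{definition}
Fix an integer $c\ge1$. A {\it tag} is a reduced word of length greater than $c$ that has no period $\pi\le c$.
\end{definition}

The inverse of a tag is a tag. Two occurrences of the same tag in a word start more than $c$ apart.

\begin{lemma}\label{lem:tag}
\begin{enumerate}
\item Let $x$ be reduced of length $3c$. If $x_2\cdots x_{3c}$ has period $\pi\le c$ and $x_1\ne x_{1+\pi}$, then $x$ is a tag.
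\item Let $u$ be reduced of length at least $3c$. If no subword of $u$ of length $3c$ is a tag, then $u$ has a period $\pi\le c$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $x$ had a period $\pi'\le c$ we would get $x_1=x_{1+\pi'}=x_{1+\pi'+\pi}=x_{1+\pi}$. This proves (1). For (2), let $\pi\le c$ be a period of $u[0,3c]$. If $\pi$ is not a period of $u$, take the least $j$ with $u_j\neq u_{j-\pi}$. By (1) the inverse of $u[j-3c,j]$ is a tag, a contradiction.
\end{proof}

\subsection{Trajectories.}\label{sec:traj}
Suppose that the letters act on a set, from the right. The {\it trajectory} of a reduced word $u$ from $v_0$ is the path in the Schreier graph with vertices $v_i=v_0^{u[0,i]}$. It does not backtrack. A position $i$ is {\it $g$-lonely} if $v_j\neq v_i$ for all positions $j$ with $0<|j-i|\le g$.

If $i<m<j$ and $v_m$ occurs only once among $v_i,\ldots,v_j$, then the edge from position $m$ to position $m+1$ is private in the subpath from $i$ to $j$.

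If $v_0$ is uniform and independent of the action, then so is every $v_i$. Hence a subpath of a random trajectory is distributed like the random trajectory of the corresponding subword.

\subsection{Closing up along a private edge.}
The next lemma is the counterpart, for uniform permutations, of the observation in \cite{Gla} that a private edge makes a product Haar-random.

\begin{lemma}\label{lem:private}
Let the letters act as independent uniform permutations of $N$ points, and let $v_0$ be independent of them. Let $u$ be reduced of length $m<N$, and fix $1\le k\le m$. The probability that $v_m=v_0$ and that the $k^{th}$ edge of the trajectory is private is at most $1/(N-m)$.
\end{lemma}
\begin{proof}
Expose the trajectories of $u[0,k-1]$ and of $u[k,m]^{-1}$ from $v_0$, and call their endpoints $y$ and $y'$. On the event in question, the edge labeled $u_k$ leaving $y$ has not been exposed, and it ends at $y'$. The endpoint of an unexposed edge is uniform among at least $N-m$ points.
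\end{proof}

\section{The main technical theorem and its consequences}\label{sec:applications}
\subsection{Routing many words through one graph.}
Fix integers $c<h$ and $L\ge 2c$. A {\it tagged tree} is a folded tree of the following shape. It has a path of length between $2c$ and $L$, called the {\it trunk}. From each end of the trunk hang either one or two paths of length $h$, labeled by tags. If there are two, their labels differ and their common initial parts are identified. So a tagged tree has at most four leaves.

Let $r_N(g)$ be the supremum, over all reduced words and all positions, of the probability that the position is not $g$-lonely. Here the letters act as independent uniform permutations of $N$ points, and the starting point is uniform.

\begin{theorem}\label{thm:technical}
\begin{enumerate}
\item For all integers $B\ge2$ and $j\ge0$ we have $r_N(B^j)\le 8\cdot3^jB^{j+1}/N$.
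\item Let $T_1,\ldots,T_K$ be tagged trees. Suppose that
$$r_N(L)\le \frac1{10},\qquad N\ge 20000\,\frac{L^2(c+K)}{c^2}.$$
Then there are a folded graph $G$ and label-preserving maps $T_k\to G$ that send the leaves of all the $T_k$ to distinct leaves of $G$. The graph $G$ consists of disjoint rooted trees, attached at their roots only, and $O(N\log 2K)$ further vertices. The rooted trees have depth at most $c+h$, and their leaves other than the roots are exactly the images of the leaves of the $T_k$.
\end{enumerate}
\end{theorem}

In particular $G$ has $O(N\log 2K+Kh)$ vertices. This can be far less than $KL$.

\subsection{Cutting a word into blocks.}
We begin the proof of Theorem \ref{thm:main}. Put
$$B=\lceil \ell^{1/5}\rceil\ge2,\qquad c=B^2,\qquad L=B^3,\qquad h=3c.$$
Take two new letters $y,z$ and conjugate $w$ by the tag $yz^{3c-1}$. This does not affect whether $w$ is a law of a given group. From now on $w$ denotes the conjugate. It is reduced, it has length $\ell'=\ell+6c$, and it begins and ends with tags of length $3c$.

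Call a position $i$ a {\it mark} if $w[i,i+3c]$ is a tag. The first mark is $0$ and the last is $\ell'-3c$. We choose marks
$$0=i_1\le j_1<i_2\le j_2<\cdots<i_K\le j_K=\ell'-3c$$
as follows. Given $i_k$, let $j$ be the largest mark not exceeding $i_k+L$. If no mark is at least $j+3c$, let $j_k$ be the last mark and stop. Otherwise let $i_{k+1}$ be the least mark that is at least $j+3c$, and let $j'$ be the mark preceding it. Thus $j\le j'<j+3c$.
\begin{itemize}
\item If $i_{k+1}-j'\le 5c$, put $j_k=j$. Then $3c\le i_{k+1}-j_k<8c$. We call this a {\it short junction}.
\item If $i_{k+1}-j'>5c$, put $j_k=j'$. Then $j_k$ and $i_{k+1}$ are consecutive marks. We call this a {\it long junction}.
\end{itemize}
In all cases $j_k-i_k<L+3c$ and $i_{k+1}>i_k+L$. Hence
$$K\le \ell'/L+1\le 2B^2.$$
The $k^{th}$ {\it block} is the path labeled $w[i_k,j_k+3c]$. We regard the blocks as disjoint graphs.

\subsection{Preparing the long junctions.}\label{sec:prepare}
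Let $(j,i)=(j_k,i_{k+1})$ be a long junction. By Lemma \ref{lem:tag}(2) the word
$$\rho_1\cdots\rho_R=w[j+1,i+3c-1],\qquad R=i-j+3c-2,$$
has a period $\pi\le c$. Extend it to a sequence $(\rho_t)_{t\in\Z}$ of period $\pi$. This sequence is reduced. Since $j$ and $i$ are marks,
\begin{equation}\label{eq:break}
w_{j+1}\neq\rho_0,\qquad w_{i+3c}\neq\rho_{R+1}.
\end{equation}
We will wrap this stretch around a short cycle. To reserve room for the cycle we attach two {\it spurs}, each a path of length $3c-1$:
\begin{itemize}
\item to block $k$, at position $j+1$, a path labeled $\rho_0^{-1}\rho_{-1}^{-1}\cdots\rho_{2-3c}^{-1}$;
\item to block $k+1$, at position $i+3c-1$, a path labeled $\rho_{R+1}\cdots\rho_{R+3c-1}$.
\end{itemize}
Both start at interior vertices of their blocks. Neither folds onto its block, by (\ref{eq:break}) and because $\rho$ is reduced.

Let $T_k$ be the $k^{th}$ block together with its spurs, of which there are at most two. If both start at the same position $a$, we identify their common initial parts. Their labels are then still different. Indeed, let $\rho,\rho'$ be the sequences of the preceding and the following junction. Equal labels would mean that $\rho_{R+t}=(\rho'_{1-t})^{-1}$ for $1\le t\le3c-1$, and hence for all $t$ by Fine--Wilf. At $t=0$ this says $w_a=w_{a+1}^{-1}$, which is false. So in all cases $T_k$ is a folded tree, and the ends of the block and of the spurs are distinct leaves.

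We claim that $T_k$ is a tagged tree when $j_k-i_k\ge5c$. Its trunk is $w[i_k+3c,j_k]$, of length between $2c$ and $L$. The paths from the trunk to the two ends of the block are labeled by tags, because $i_k$ and $j_k$ are marks. In the notation of the relevant junction, a path from the trunk to the end of a spur has one of the labels
$$w_{j+1}\,\rho_0^{-1}\cdots\rho_{2-3c}^{-1},\qquad w_{i+3c}^{-1}\,\rho_{R+1}\cdots\rho_{R+3c-1}.$$
The letter in place $1+\pi$ is $\rho_1^{-1}=w_{j+2}^{-1}$ in the first word and $\rho_R=w_{i+3c-1}$ in the second. Since $w$ is reduced, it differs from the first letter in both cases. By Lemma \ref{lem:tag}(1) both words are tags.

\subsection{Splicing.}
Apply Theorem \ref{thm:technical}(2) to the trees with $j_k-i_k\geq 5c$, if there are any, taking $N=60000B^4$. Its hypotheses hold because $c+K\le3B^2$ and, by part (1), $r_N(L)\le216B^4/N$. Add each remaining $T_k$ as a separate component of size $O(c)$. We obtain a folded graph with $O(B^4\log B)$ vertices in which the leaves of all the $T_k$ are distinct leaves. We now connect these leaves.

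At a short junction, join the end of block $k$ to the start of block $k+1$ by a new path labeled $w[j_k+3c,i_{k+1}]$. If this word is empty, identify the two leaves. The cost is at most $5c$ vertices.

At a long junction keep the notation of \ref{sec:prepare}. Choose a multiple $M_0$ of $\pi$ with $12c\le M_0\le13c$, and write $R=qM_0+r$ with $|r|\le M_0/2$. Since $R\ge8c-1$, we have $1\le q\le\ell'$. Let $a$ be the least positive integer not dividing $q$. By Chebyshev's estimate $a=O(\log B)$. Put $M=aM_0$, and let $e$ be the residue of $R$ modulo $M$. As $a\nmid q$,
$$6c\le e\le M-6c .$$
Add two new paths:
\begin{itemize}
\item one labeled $\rho_{3c}\cdots\rho_{e-3c+1}$, from the end of block $k$ to the start of block $k+1$;
\item one labeled $\rho_{e+3c}\cdots\rho_{M-3c+1}$, from the end of this junction's spur on block $k+1$ to the end of its spur on block $k$.
\end{itemize}
Since $e\equiv R$ and $M\equiv0$ modulo $\pi$, there is now a closed path labeled $\rho_1\cdots\rho_M$. It starts at position $j+1$ and runs to the end of block $k$. It follows the first new path, and then block $k+1$ up to position $i+3c-1$. It returns along one spur, the second new path, and the other spur.

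The end of block $k$ is reached after $3c-1$ steps of this closed path, and the start of block $k+1$ after $e-3c+1$ steps. Because $e\equiv R \pmod M$, the word
$$w[j+3c,i]=\rho_{3c}\cdots\rho_{R-3c+1}$$
leads from the former to the latter, winding around as often as necessary. The cost is $O(c\log B)$ vertices.

Each leaf was used at most once, and the two letters meeting there are consecutive letters of a reduced word. So the resulting graph is folded. It has
$$O(B^4\log B+Kc\log B)=O(\ell^{4/5}\log\ell)$$
vertices. In it $w$ leads from the start of the first block to the end of the last block, and these are different leaves. This proves the bound on $D(w)$.

Finally, a law of $\Sym(n)$ of length $\ell\le n^2$ satisfies $n<D(w)\le 2C\ell^{4/5}\log n$. Theorem \ref{thm:main} follows. \qed

\subsection{Iterating the construction.}
We prove Theorem \ref{thm:powerfree}. We may assume that $\ell$ is large in terms of $E$. Put $B=\lceil\exp\sqrt{\log\ell}\,\rceil$.

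At stage $j$ we will have a folded graph in which $w$ leads from a vertex $p$ to a vertex $p'\ne p$. It comes with at most $K_j$ edge-disjoint {\it arcs} of length at most $L_j$. An arc is a path, labeled by a subword of $w^{\pm1}$, whose interior vertices have degree two and differ from $p$ and $p'$. Initially we cut the path of $w$ into arcs, with $K_0=L_0=\lceil\sqrt\ell\,\rceil$.

Suppose that $L_j>B^2$. Put $c=\lfloor L_j/(4EB)\rfloor\ge1$ and $h=Ec$. As $w$ contains no $E$-th power, every subword of $w^{\pm1}$ of length $h$ is a tag. So every arc of length at least $2c+2h$ is a tagged tree with two leaves. Apply Theorem \ref{thm:technical} to these arcs, with $L=L_j$. Choose $i$ with $B^{i-1}<L_j\le B^i$. Then $3^i=O(B^2)$, so part (1) shows that we may take
$$N=O_E\big(B^4(K_j+L_j)\big).$$
Delete the edges and interior vertices of these arcs, and glue the corresponding leaves of $G$ to their endpoints. The labels leaving each remaining old vertex are unchanged, so the graph is still folded. The path of $w$ crossed every arc that it entered from end to end. Hence $w$ still leads from $p$ to $p'$.

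A rooted forest with $\lambda$ leaves splits at its roots and branch points into at most $2\lambda$ paths, each lying on a path from a root to a leaf. The new arcs are these paths in the rooted trees of $G$, together with the old arcs that were too short to be replaced. All have length at most $2c+2h\le L_j/B$. So we may take $K_{j+1}=4K_j$ and $L_{j+1}=\lfloor L_j/B\rfloor$. The number of vertices not interior to arcs has grown by $O(N\log 2K_j)$.

After at most $\sqrt{\log\ell}$ stages we reach $L_j\le B^2$, and $K_j\le B^2K_0$ throughout. The final graph therefore has at most $\sqrt\ell\,B^{O_E(1)}$ vertices. \qed

\section{Proof of the main technical theorem}\label{sec:proof}
\subsection{The return estimate.}
A trajectory can come back to a vertex along the edge by which it left, with no newly exposed edge landing there. For this reason direct exposure only gives $r_N(g)=O(g^2/N)$; compare \cite{Ebe}. Private edges do better. We claim that
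\begin{equation}\label{eq:rec}
r_N(Bg)\le 3B\left(r_N(g)+\frac{4Bg}{N}\right)\qquad\text{if } N\ge4Bg .
\end{equation}

Fix a position $s$, and discard the positions at distance more than $Bg$ from it. Call the remaining positions congruent to $s$ modulo $g$ {\it probes}. There are at most $3B$ of them, so all are $g$-lonely except with probability $3B\,r_N(g)$.

Suppose that all probes are $g$-lonely and that $s$ is not $Bg$-lonely. Among pairs consisting of a probe $m$ and a position $t\neq m$ with $v_t=v_m$, choose one that minimizes $\Delta=|t-m|$. Then $\Delta>g$. So the probe $m'$ next to $m$ in the direction of $t$ lies strictly between $m$ and $t$. Every position from $m$ to $t$ is at distance less than $\Delta$ from $m'$. By minimality, $v_{m'}$ occurs only once in this range. By \ref{sec:traj}, the closed subpath between $m$ and $t$ has a private edge, in a place determined by $m$ and $t$.

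There are at most $3B\cdot2Bg$ pairs $(m,t)$. For each of them Lemma \ref{lem:private} bounds the probability of this outcome by $1/(N-2Bg)\le2/N$. This proves (\ref{eq:rec}).

Now $r_N(1)\le2/N$. If $N\ge4B^j$, induction using (\ref{eq:rec}) gives
$$r_N(B^j)\le(8\cdot3^j-6)B^{j+1}/N.$$
For smaller $N$ there is nothing to prove. This establishes Theorem \ref{thm:technical}(1).

\subsection{Ports and passages.}
Take the Schreier graph of independent uniform permutations of $N$ points. Declare each vertex to be a {\it port}, independently, with probability $p=1/(10L)$. Put
$$\mu=Nc^2p^2\ge200(c+K).$$

Fix one of the trees, and let $u$ be the label of its trunk, of length $m$. A {\it candidate} is a triple $(v_0,s,t)$, with $0\le s<c$ and $m-c<t\le m$, such that $s$ and $t$ are both $L$-lonely on the trajectory of $u$ from $v_0$. Its {\it ends} are the vertices $v_s$ and $v_t$. They are distinct, and neither occurs anywhere else on the trajectory. A candidate is a {\it passage} if its ends are ports and $v_{s+1},\ldots,v_{t-1}$ are not.

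\begin{lemma}\label{lem:passages}
With probability at least $1/32$ the tree has at least $50K$ passages.
\end{lemma}
\begin{proof}
Let $X$ be the number of passages. Then
$$\E X\ge Nc^2\,(1-2r_N(L))\,p^2(1-p)^L\ge\mu/2 .$$
For the second moment, fix the permutations and one candidate. A trajectory is determined by its vertex at any given position. So at most $2c^2$ candidates have a given vertex as an end, and at most $4c^2$ share an end with the fixed candidate. At most $2c$ share both ends: the choice of $s$ and of $v_s$ determines the trajectory, and loneliness then determines $t$. Therefore
$$\E X^2\le Nc^2p^2\left(Nc^2p^2+4c^2p+2c\right)\le\mu(\mu+3c)\le2\mu^2 .$$
By the Paley--Zygmund inequality, $\P(X\ge\mu/4)\ge(\E X)^2/(4\,\E X^2)\ge1/32$.
\end{proof}

Take the disjoint union of $\lceil32\log2K\rceil$ independent copies of the graph with its ports. A given tree has fewer than $50K$ passages in the union with probability at most $1/(2K)$. So we can fix an outcome $Z$ in which every tree has at least $50K$ passages. The graph $Z$ has $O(N\log2K)$ vertices.

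\subsection{Choosing compatible passages.}
A passage $(v_0,s,t)$ assigns an {\it address} to each leaf of its tree. For a leaf hanging from the final end of the trunk, the address is the pair $(v_t,f)$, where $f$ is the label of the path in the tree from position $t$ to the leaf. For a leaf at the initial end we use $v_s$ and position $s$. In both cases $f$ ends with a tag. Two addresses {\it clash} if they have the same port and the word of one is a prefix of the word of the other, equality included.

The addresses given by a single passage do not clash. Leaves at opposite ends have different ports, and leaves at the same end have different words of equal length.

We choose passages for $T_1,\ldots,T_K$ in turn, avoiding all clashes. Fix an address $(\beta,f')$ that is already in use. Fix also a leaf of the current tree, say at the final end, with tag $\tau$. The possible words for this leaf are $f_t=u[t,m]\,\tau$, where $t$ takes $c$ consecutive values.
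\begin{itemize}
\item At most one $f_t$ is a prefix of $f'$. Otherwise $\tau$ would occur in $f'$ at two places less than $c$ apart.
\item At most one $f_t$ has $f'$ as a prefix. Otherwise the tag ending $f'$ would occur in $u\tau$ at two places less than $c$ apart.
\end{itemize}
For each $t$ there is at most one passage with $v_t=\beta$. Indeed the trajectory is determined, and $s$ must be its last visit to a port before time $t$. So the address and the leaf together rule out at most two passages. The same holds at the initial end, by symmetry.

There are fewer than $4K$ addresses in use and at most four new leaves. Thus fewer than $32K$ of the $50K$ passages are ruled out, and the choice can be made.

\subsection{Assembling the graph.}
Take the subgraph of $Z$ formed by the chosen paths $v_s,\ldots,v_t$. Cut it open at the ports, replacing each port by one new vertex of degree one for every edge at that port. Call the new vertices {\it sockets}. The result is folded. The chosen paths meet ports only at their ends, so each survives as a path between two sockets.

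At each socket, collect the words of the addresses coming from the path ends that lie there. Attach the tree of prefixes of these words, with its root at the socket. Let $G$ be the resulting graph.

Each $T_k$ maps to $G$. The part of its trunk between $s$ and $t$ follows the chosen path, and the rest goes into two of the attached trees. Since $T_k$ is folded, none of its address words at a socket begins with the label of the old edge leaving that socket. So $G$ is folded. Since there are no clashes, no word at a socket is a prefix of another. Hence the leaves of the $T_k$ go to distinct leaves of $G$, and they account for all leaves of the attached trees other than the roots. All address words have length at most $c+h$. This completes the proof of Theorem \ref{thm:technical}. \qed

\section{Towers}\label{sec:tower}
We prove Theorem \ref{thm:tower}. In a tower, a private edge helps only from the level at which it appears. So we have to keep track of levels as well as scales.

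\subsection{Sections along a private edge.}
For a vertex $v$ of the tree, the {\it section} of $a\in W(H)$ at $v$ is the element of $W(H)$ describing how $a$ maps the subtree below $v$ to the subtree below $v^a$. Given $X_n$, the sections attached to its edges are independent and Haar-random. The section of a word is the product of these, or their inverses, along its trajectory.

Fix a reduced word $w$ of length $\ell$, and let $\xi$ be a uniform ray in the tree, independent of the action. Consider the trajectory of $w$ in $X_n$ starting at the vertex of $\xi$. Write $i\sim_n j$ if positions $i$ and $j$ give the same vertex. These equivalence relations become finer as $n$ grows. Let $\F_n$ be generated by the action on the first $n$ levels and the first $n$ digits of $\xi$. The following is the case of a single word in Glasner's argument \cite{Gla}.

\begin{lemma}\label{lem:section}
On the event that $i\sim_nj$ and that the subpath of $X_n$ between positions $i$ and $j$ has a private edge, $\P(i\sim_{n+k}j\mid\F_n)=d^{-k}$.
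\end{lemma}
\begin{proof}
Say $i<j$. The section of $w[i,j]$ has the form $\alpha\gamma^{\pm1}\delta$, where $\gamma$ is Haar-random and independent of $(\alpha,\delta)$. So it is Haar-random. The digits of $\xi^{w[0,i]}$ after the $n^{th}$ are uniform, even when we condition on $\F_n$ and on all the sections. Since $W_k(H)$ is transitive on $d^k$ points, the next $k$ digits are fixed with probability $d^{-k}$.
\end{proof}

\subsection{Doubling the scale.}
Let $\tau_g(i)$ be the first level at which position $i$ is $g$-lonely. Put $\theta=3/2$ and
$$S(g)=\sum_{i=0}^{\ell}\E\,\theta^{\tau_g(i)}.$$

\begin{lemma}\label{lem:double}
We have $S(1)\le5(\ell+1)$, and $S(2g)\le31\,S(g)$ for all $g\ge1$.
\end{lemma}
\begin{proof}
If an integer random variable $\tau$ satisfies $\P(\tau>k)\le R\,2^{-k}$ for all $k\ge0$, then
\begin{equation}\label{eq:moment}
\E\,\theta^\tau\le1+\sum_{k\ge0}(\theta^{k+1}-\theta^k)R\,2^{-k}=1+2R .
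\end{equation}
A path of length one has a private edge. So Lemma \ref{lem:section} gives $\P(\tau_1(i)>k)\le2\cdot2^{-k}$, and the bound on $S(1)$ follows.

For the second bound we may assume that $S(g)$ is finite. Define the stopping time
$$\sigma(i)=\max\{\tau_g(i-g),\tau_g(i),\tau_g(i+g)\},$$
omitting positions that are out of range. Then
\begin{equation}\label{eq:sigma}
\sum_i\theta^{\sigma(i)}\le3\sum_i\theta^{\tau_g(i)}.
\end{equation}
Call $j$ a {\it partner} of $i$ if $0<|j-i|\le2g$ and $j\sim_{\sigma(i)}i$. Let $R(i)$ be the number of partners.

A partner $j$ is more than $g$ away from $i$. So one of the positions $i\pm g$ lies strictly between $i$ and $j$, within distance $g$ of every position from $i$ to $j$. It is $g$-lonely at level $\sigma(i)$, and therefore the subpath between $i$ and $j$ has a private edge at that level. Position $i$ is $2g$-lonely as soon as it has separated from all its partners. By Lemma \ref{lem:section} and (\ref{eq:moment}),
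\begin{equation}\label{eq:cond}
\E\big(\theta^{\tau_{2g}(i)}\mid\F_{\sigma(i)}\big)\le\theta^{\sigma(i)}(1+2R(i)).
\end{equation}

A single $R(i)$ may be large, so we bound these numbers on average. There are two kinds of partners.

First, consider partners $j$ that are themselves $g$-lonely at level $\sigma(i)$. They are more than $g$ apart, so $i$ has at most one of them on each side.

Second, consider partners with $\tau_g(j)>\sigma(i)$. We charge these to $j$. Fix $j$ and a level $n<\tau_g(j)$. The positions $i$ that have $\sigma(i)=n$ and have $j$ as a partner are $g$-lonely and mutually equivalent at level $n$. So they are more than $g$ apart. They lie within $2g$ of $j$, and hence there are at most four of them.

Using (\ref{eq:sigma}) we conclude that
$$\sum_iR(i)\theta^{\sigma(i)}\le2\sum_i\theta^{\sigma(i)}+4\sum_j\sum_{n<\tau_g(j)}\theta^n\le14\sum_i\theta^{\tau_g(i)}.$$
Now sum (\ref{eq:cond}) over $i$ and take expectations. This gives $S(2g)\le(3+28)S(g)$.
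\end{proof}

\subsection{Embedded lifts.}
Let $g$ be a power of two with $\ell\le g<2\ell$. By Lemma \ref{lem:double},
$$S(g)\le5(\ell+1)g^5\le320\,\ell^6.$$
If the trajectory in $X_n$ repeats a vertex, then $\tau_g(i)>n$ for some $i$. By Markov's inequality this has probability at most $S(g)\theta^{-n}$. This proves Theorem \ref{thm:tower}(1). A path with distinct vertices has distinct edges, so the conjecture of \cite{GHSSV} follows.

\subsection{Girth.}
Put $\ell=\lfloor2^{n/15}\rfloor$ and $m=\lceil\log_{3/2}(640\,\ell^6)\rceil$. By part (1), any non-empty reduced word of length at most $\ell$ in independent uniform elements of $W_m(H)$ is trivial with probability at most $1/2$. Since $2^m=O(\ell^{10.3})$, we have $d^{n-m}\ge\ell^4$ for large $n$.

Let $w$ be a non-empty reduced word of length at most $\ell$, and condition on $X_{n-m}$. There are $d^{n-m}$ trajectories of $w$ in this graph. Each meets at most $(\ell+1)^2$ of them, itself included. So at least $\ell^4/(\ell+1)^2$ can be chosen pairwise disjoint.

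The sections of $w$ along the chosen trajectories are non-empty reduced words in disjoint sets of independent Haar-random elements. If $w$ is trivial in $W_n(H)$, then all of them are trivial in $W_m(H)$. This has probability at most $2^{-\ell^4/(\ell+1)^2}$. There are at most $(2k)^{\ell+1}$ words to consider, and the union bound proves Theorem \ref{thm:tower}(2). \qed

\section{The comparison with separating words}\label{sec:compare}
\subsection{Positive words.}
Let $u\neq v$ be words of length at most $\ell$ that involve no inverse letters. Robson \cite{Rob2} showed that they can be told apart by permutations of $O(\sqrt\ell)$ points. In our notation, $D(uv^{-1})=O(\sqrt\ell)$. Such constructions can use a clock, since the number of letters read modulo a prime is the value of a homomorphism. For a general reduced word this clock is not available, because inverse letters turn it back. Theorem \ref{thm:powerfree} recovers Robson's exponent for all reduced words without high powers, and Theorem \ref{thm:main} gives a power saving with no hypothesis.

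\subsection{What remains open.}
We do not know whether $D(w)\le\ell^{1/2+o(1)}$ for all $w$. The obstacle to iterating Theorem \ref{thm:technical} in general is that the arcs in the attached trees may be periodic, in which case they carry no tags. The true length of the shortest law of $\Sym(n)$ is not determined here. It lies between $n^{5/4-o(1)}$ and the quasi-polynomial bound of \cite{KT}. For the groups $G=W_n(\Z/p\Z)$, the girth of a random Cayley graph now lies between two powers of $\log|G|$. We have not tried to optimize the lower exponent.

\end{document}
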